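\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, a4wide, enumerate}

\title{Holomorphic disks in hulls of totally real surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\re}{\mathbb{R}}
\newcommand{\dd}{\mathbb{D}}
\newcommand{\cd}{\mathbb{C}^2}
\newcommand{\e}{\varepsilon}
\newcommand{\fr}{\partial}
\newcommand{\om}{\Omega}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\tM}{\widetilde M}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{theo}{Theorem}
\theoremstyle{remark}
\newtheorem{rmk}[prop]{Remark}

\begin{document}

\begin{abstract}
Let $M$ be a smooth compact totally real surface in $\cd$, with or without boundary. We prove that if the polynomial or the rational hull of $M$ is larger than $M$, then it contains a holomorphic disk, and even one lying in its topological boundary. This settles the totally real case of an old question of Wermer; the corresponding statement in $\cc^3$ is known to be false. The proof rests on a local criterion, which produces a disk whenever two disjoint pseudoconcave sets nearly touch. We also apply this criterion to hulls of neighborhoods of arbitrary compact sets, and to the Levi problem on complex surfaces.
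\end{abstract}

\maketitle

\section*{Introduction}

This paper is concerned with the existence of holomorphic disks in hulls, and more generally in closed sets obeying the maximum principle, in complex dimension two.

We first recall some vocabulary. The {\em polynomial hull} $\widehat K$ of a compact set $K\subset\cd$ is the set of points $x$ such that $\abs{P(x)}\leq \max_K\abs{P}$ for every polynomial $P$. Its {\em rational hull} $r(K)$ is the set of points $x$ such that every algebraic curve through $x$ meets $K$. Our results hold for both, and we write $h(K)$ for either of them. A closed subset $X$ of an open set $\om\subset \cd$ is {\em pseudoconcave} if $B\setminus X$ is pseudoconvex for every ball $B\subset\om$. Complex curves are pseudoconcave, and so is $h(K)\setminus K$ in $\cd\setminus K$. A {\em holomorphic disk} is the image of a non-constant holomorphic map defined on the unit disk $\dd$.

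\medskip

Stolzenberg \cite{stolzenberg} and Wermer \cite{we} discovered that a non-trivial hull may contain no holomorphic disk. Such {\em Wermer examples} can be rather large. They can carry positive closed currents \cite{ds}, and Dujardin \cite{du} showed that they can carry currents $T$ with $T\wedge T=0$ and potentials of class $C^{1,\alpha}$ for all $\alpha<1$. Disks reappear when the potential is $C^2$, by a recent theorem of Yang and You \cite{yy} which extends that of Bedford and Kalka \cite{bk}. So regularity in the interior of the hull can force analytic structure.

An older question is whether regularity of $K$ itself does. For manifolds in $\cd$ it was raised by Wermer more than sixty years ago (see the introduction of \cite{izzo}). The answer is yes for smooth curves, whose hulls are obtained by adding an analytic set (see \cite{stout}). It is also yes for real hypersurfaces, for simple local reasons. For surfaces, small disks are attached near elliptic complex tangencies \cite{bishop65}, so the basic global case is that of a {\em totally real} surface $M$, that is, one with no complex tangent line.

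If $M$ has no boundary, Alexander \cite{al96} obtained a disk in $\widehat M$ by Gromov's method. In this situation $\widehat M\neq M$ for topological reasons. When $M$ has boundary, or when the rational hull is considered, the hull may or may not be trivial. It is non-trivial for some totally real disks \cite{hw}, for instance. Duval and Gayet \cite{dg} found Riemann surfaces in the non-trivial rational hulls of unknotted totally real tori of the unit sphere. In the negative direction, the standard torus of $\cd$ has compact subsets whose hulls are Wermer examples \cite{al98}, and every compact surface has a smooth totally real embedding in $\cc^3$ whose polynomial hull is non-trivial and contains no disk (Izzo and Stout \cite{is}, see also \cite{isw, aw}). As far as we know the question in $\cd$ was open even for totally real disks. Our main result answers it.

\begin{theo}\label{thm:main}
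Let $M\subset\cd$ be a compact totally real surface of class $C^\infty$, with smooth, possibly empty, boundary. Let $h(M)$ be its polynomial or its rational hull. If $h(M)\neq M$, then $h(M)\setminus M$ contains a holomorphic disk. This disk can be found in the topological boundary of $h(M)$.
\end{theo}

We actually obtain a set of points lying on such disks whose closure is pseudoconcave off $M$, see Theorem \ref{thm:refined}. By the examples just mentioned, one can neither replace $M$ by an arbitrary compact subset of a totally real surface, nor replace $\cd$ by $\cc^3$.

Combined with the approximation theorem of H\"ormander and Wermer \cite{hw}, Theorem \ref{thm:main} says that a disk in $\widehat M$ is the only obstruction to the density of polynomials in $C(M)$. For example, if $f\in C^\infty(\overline\dd)$ and $\fr f/\fr\overline z$ does not vanish, then either the polynomials in $z$ and $f$ are dense in $C(\overline \dd)$, or the hull of the graph of $f$ contains a disk.

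\medskip

The disks are produced by the following local statement. Here $\limsup X_j$ is the set of cluster points of sequences $a_j\in X_j$.

\begin{theo}\label{thm:contact}
For $j\geq 1$, let $X_j$ and $Y_j$ be disjoint pseudoconcave subsets of an open set $\om\subset\cd$. Assume that there are points $x_j\in X_j$ and $y_j\in Y_j$, converging to the same point $p\in\om$, and a constant $\Lambda$, such that
$$\abs{x_j-y_j}\leq \Lambda\, \dist(X_j,Y_j).$$
Then $\limsup X_j$ contains a holomorphic disk through $p$.
\end{theo}

To see why this is plausible, think of two level curves $\set{P=0}$ and $\set{P=c}$. The gap between them is about $\abs{c}/\abs{\nabla P}$. The hypothesis then says that $\abs{\nabla P}$ is nearly maximal at $x_j$, and by the Schwarz Lemma the curve cannot branch close to this point. In the theorem, however, the sets are arbitrary: they may be thick at the scale of the gap, and they need not carry closed currents. The closest earlier results that we know of are Shcherbina's theorem on pseudoconcave graphs \cite{shcherbina}, and the recent theorem of Nemirovski, Reppekus and Shcherbina \cite{nrs} on hulls touching a pseudoconvex boundary. In both, the set under study lies in a hypersurface given in advance.

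Here are two other consequences of Theorem \ref{thm:contact}. The first one shows that, for any compact set, the hulls of most of its neighborhoods are bounded by disks almost everywhere.

\begin{theo}\label{thm:sard}
Let $K\subset\cd$ be a compact set and let $K_s=\set{\dist(\cdot,K)\leq s}$. For almost every $s>0$ the following holds. Through almost every point of $\fr h(K_s)\setminus K_s$, relative to 3-dimensional Hausdorff measure, there passes a holomorphic disk contained in $\fr h(K_s)$, and these points are dense in $\fr h(K_s)\setminus K_s$.
\end{theo}

The second one concerns the Levi problem. We write psh for plurisubharmonic.

\begin{theo}\label{thm:levi}
Let $S$ be a complex surface admitting a continuous psh exhaustion function. Then $S$ is Stein if and only if there is no holomorphic disk on which all continuous psh functions on $S$ are constant.
\end{theo}

Under smoothness assumptions on the exhaustion, analytic structure in the obstruction to being Stein was found by S\l odkowski and Tomassini \cite{st}, see also \cite{mst}. In the absence of an exhaustion, the set where bounded psh functions degenerate can be a Wermer example \cite{hst}.

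\medskip

Theorem \ref{thm:contact} is proved in Section \ref{sec:contact}. We use the Ohsawa--Takegoshi theorem to construct, in the gap between the two sets, a curve which lifts to $\cc^3$ with bounded area. To deduce Theorem \ref{thm:main}, we take a thin neighborhood of an algebraic curve passing just outside the hull, and we thicken the hull until it hits this neighborhood. Section \ref{sec:sliding} explains how to do the thickening so that $M$ only slides along itself, and so that the first contact cannot take place near $M$. The proof is completed in Section \ref{sec:refined}. Section \ref{sec:misc} contains the other applications.

\section{Pseudoconcave sets in near contact}\label{sec:contact}

We write $B_r=B(0,r)$, $d_X=\dist(\cdot,X)$ and $X^\rho=\set{d_X<\rho}$. Pseudoconvex open sets are not required to be connected.

\subsection{Background}
We will use the following classical facts.

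\begin{enumerate}[(F1)]
\item A closed set $X\subset\om\subset\cd$ is pseudoconcave if and only if
$$\sup_{X\cap \overline B}\phi=\sup_{X\cap\fr B}\phi$$
for every closed ball $\overline B\subset\om$ and every function $\phi$ psh near $X\cap\overline B$. It suffices to test this with $\phi=\log\abs{P}$, where $P$ is a polynomial, and the property is local \cite{slod81, slod86}. In particular $X$ has no isolated point, and no psh function has a strict local maximum on $X$.

\item If $K$ is compact, then $h(K)\setminus K$ and $\fr h(K)\setminus K$ are pseudoconcave in $\cd\setminus K$. For the first set this follows from (F1) and Rossi's local maximum principle \cite{rossi}. For the second one, note in addition that $h(K)$ is an intersection of pseudoconvex open sets, so that its interior is pseudoconvex.

\item (Ohsawa--Takegoshi \cite{ot}) Let $D\subset B_5$ be a pseudoconvex open set, $\varphi$ a psh function on $D$ and $L$ a complex line. Any holomorphic function $H_L$ on $D\cap L$ with $\int_{D\cap L}\abs{H_L}^2e^{-\varphi}<\infty$ has a holomorphic extension $H$ to $D$ such that
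$\int_D\abs{H}^2e^{-\varphi}\leq C\int_{D\cap L}\abs{H_L}^2e^{-\varphi}$, where $C$ is an absolute constant.

\item (Bishop \cite{bishop64}, see \cite{chirka}) A sequence of closed analytic curves in a complex manifold, with locally uniformly bounded areas, has a subsequence which converges as currents, and locally in the Hausdorff sense, to a possibly empty analytic curve with positive multiplicities.
\end{enumerate}

\subsection{A mean value inequality}
The usual mean value inequality on a ball of radius $\rho$ in $\cd$ costs a factor $\rho^{-4}$. Along a pseudoconcave set we only lose $\rho^{-2}$, as we would along a curve. The lemma can be viewed as a dual form of a Lelong type estimate for the currents of \cite{ds}.

\begin{lem}\label{lem:mean}
Let $X$ be pseudoconcave in $B(x,2)$, with $x\in X$. Let $0<\rho<1/20$ and let $H$ be holomorphic in $X^\rho\cap B(x,2)$. Then, with an absolute constant $C$,
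$$\abs{H(x)}^2\leq \frac{C}{\rho^{2}}\int_{X^\rho\cap B(x,1)}\abs{H}^2.$$
\end{lem}

\begin{proof}
We may assume that $x=0$ and that the integral is finite. Fix a smooth function $\chi$, equal to 1 on $B_{1/3}$ and supported in $B_{1/2}$. By the Cauchy--Schwarz inequality, the Levi form of $\chi^2\abs{H}^2$ is bounded below by $-C\abs{H}^2$ on the shell $\Sigma=\set{1/3\leq\abs{y}\leq 1/2}$. It is nonnegative elsewhere. Put $W=X^\rho\cap\set{1/4<\abs{a}<3/4}$ and
$$\Phi(y)=\int_W\log\big(\abs{y-a}^2+\rho^2\big)\abs{H(a)}^2\,dV(a).$$
The Levi form of $\log(\abs{y-a}^2+\rho^2)$ is positive, and is at least $1/(4\rho^2)$ when $\abs{y-a}\leq\rho$. If $y\in\Sigma\cap X^{\rho/2}$ then $B(y,\rho/2)\subset W$, so the Levi form of $\Phi$ at $y$ is at least
$$\frac1{4\rho^2}\int_{B(y,\rho/2)}\abs{H}^2\geq c\rho^2\abs{H(y)}^2.$$
Therefore $\chi^2\abs{H}^2+C\rho^{-2}\Phi$ is psh in $X^{\rho/2}\cap B_2$ for a suitable $C$. At the origin and on $\fr B_1$ we have $\abs{\Phi}\leq C\int_W\abs{H}^2$. The result follows by applying (F1) on $\overline{B_1}$.
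\end{proof}

\subsection{A curve in the gap}
The main step is the following result. It concerns a single pair of sets, and its constants do not depend on the width of the gap.

\begin{prop}\label{prop:curve}
Let $X$, $Y$ be pseudoconcave in $B_6$, with $0<\delta=\dist(X,Y)<1/10$. Assume that there are $x\in X\cap B_1$ and $y\in Y\cap B_1$ with $\abs{x-y}\leq\frac32\delta$. Then there exist a holomorphic function $G$ on $B_5\setminus X$ and a closed analytic curve $V\subset B_2\times\set{\abs{\lambda}>1}$, contained in the graph of $G$, such that:
\begin{enumerate}[(i.)]
\item $\int_{B_5\setminus X^{\delta/20}}\abs{G}^2\leq C\delta^2$;
\item $V$ contains a point $(m,\lambda_0)$ with $\abs{m-x}\leq\delta$ and $3\leq\abs{\lambda_0}\leq C$;
\item $\displaystyle\int_V\Big(\omega+\frac{i\,d\lambda\wedge d\overline\lambda}{\abs{\lambda}}\Big)\leq C$, where $\omega$ is the standard K\"ahler form of $\cd$.
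\end{enumerate}
Here $C$ is an absolute constant.
\end{prop}

Let $L$ be the complex line through $x$ and $y$. Let $\Delta\subset L$ be the disk of radius $\delta/100$ centered at the midpoint of $[x,y]$. The distances from a point of $\Delta$ to $x$ and to $y$ lie between $0.49\,\delta$ and $0.76\,\delta$. In particular $\Delta$ avoids $X\cup Y$. We first construct a function which is larger on $\Delta$ than anywhere near $X$.

\begin{lem}\label{lem:peak}
There is a holomorphic function $H$ on $B_5\setminus Y$ such that:
\begin{enumerate}[(a)]
\item $\int_{B_5\setminus Y^{\delta/20}}\abs{H}^2\leq C\delta^2$;
\item $\abs{H}\leq 1$ on $X^{\delta/10}\cap B_3$;
\item $3\leq\abs{H}\leq C$ on $\Delta$, and $H(\Delta)$ has area at least $1/C$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $w$ be an isometric affine coordinate on $L$ vanishing at $y$, and let $N\geq2$ be an integer. The function $\varphi=2N\log^+(\delta/d_Y)$ is psh on $B_5\setminus Y$, because $B_6\setminus Y$ is pseudoconvex and $\delta<1$. On $L$ we have $d_Y\leq\abs{w}$, so the function $H_L=(\delta/w)^N$ satisfies
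$$\int_{L\cap B_5\setminus Y}\abs{H_L}^2e^{-\varphi}\leq\int_\cc\min\big(1,\delta/\abs{w}\big)^{2N}\leq 2\pi\delta^2.$$
By (F3) it has an extension $H_0$ to $B_5\setminus Y$ with $\int\abs{H_0}^2e^{-\varphi}\leq C\delta^2$, where $C$ does not depend on $N$.

A point of $X^{\delta/10}\cap B_3$ lies on a translate $X+\tau$ with $\abs{\tau}<\delta/10$. On the $\delta/10$-neighborhood of this translate we have $d_Y\geq\frac45\delta$, hence $e^{-\varphi}\geq(4/5)^{2N}$. Lemma \ref{lem:mean}, applied to $X+\tau$ with $\rho=\delta/10$, gives
$$\abs{H_0}\leq C_1(5/4)^N\quad\text{on } X^{\delta/10}\cap B_3,$$
where $C_1$ does not depend on $N$. Put $H=C_1^{-1}(4/5)^NH_0$. Then (b) holds, and on $\Delta$ we have $\abs{H}\geq C_1^{-1}(0.8/0.76)^N$. Fix $N$ so that this is at least 3. Now $N$ is an absolute constant. Item (a) follows from the weighted estimate, and (c) from the explicit expression of $H$ on $L$.
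\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:curve}]
Let $H$ be as in the lemma. Let $G$ be the function on $B_5\setminus X$ given by the same lemma, with the roles of $X$ and $Y$ exchanged. Then (i.) holds. Our curve will be the graph of $G$ over a part of a level curve of $H$.

Put $D=B_3\setminus(X^{\delta/10}\cup Y^{\delta/10})$ and $Z=H(\Delta)$. We claim that
\begin{equation}\label{eq:coarea}
\int_Z\bigg(\int_{D\cap\set{H=\zeta}}\abs{G}\,\omega\bigg)dA(\zeta)\leq C.
\end{equation}
By the coarea formula the left hand side is a constant multiple of $\int_{D\cap H^{-1}(Z)}\abs{G}\abs{\fr H}^2\,dV$. Cover $D$ by balls $b$ of radius $\delta/40$ centered in $D$, such that the doubled balls $2b$ have bounded overlap. These doubled balls avoid $X^{\delta/20}\cup Y^{\delta/20}$. Since $Z$ is bounded, on $H^{-1}(Z)$ the quantity $\abs{\fr H}^2$ is at most $C$ times the Laplacian of the psh function $\log(1+\abs{H}^2)$. Integrating by parts against a cut-off function, and using $\log(1+s^2)\leq s$, we get
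$$\int_{b\cap H^{-1}(Z)}\abs{\fr H}^2\leq\frac C{\delta^2}\int_{2b}\abs{H}\leq C\norm{H}_{L^2(2b)}.$$
On the other hand $\sup_b\abs{G}\leq C\delta^{-2}\norm{G}_{L^2(2b)}$. Multiply these two bounds and sum over $b$. By the Cauchy--Schwarz inequality and item (a) for $G$ and $H$, the sum is bounded. This proves \eqref{eq:coarea}.

As the area of $Z$ is bounded below, there is a regular value $\zeta\in Z$ of $H$ for which the inner integral in \eqref{eq:coarea} is at most $C$. Let
$$\Sigma=\set{a\in B_3\setminus Y,\ H(a)=\zeta}\quad\text{and}\quad \Sigma'=\Sigma\cap\set{\abs{G}>1}.$$
Since $\abs{\zeta}\geq3$, the curve $\Sigma$ avoids $X^{\delta/10}$, so $G$ is defined along $\Sigma$. Since $\abs{G}\leq1$ on $Y^{\delta/10}\cap B_3$, we have $\Sigma'\subset D$. Now $D$ is closed in $B_3$, and $G$ and $H$ are holomorphic near $D$. It follows that the graph $V$ of $G$ over $\Sigma'\cap B_2$ is a closed analytic curve in $B_2\times\set{\abs{\lambda}>1}$. It satisfies (ii.), because $\Sigma$ meets $\Delta$.

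It remains to prove (iii.) By the choice of $\zeta$ we have $\int_{\Sigma'}\omega\leq\int_{\Sigma'}\abs{G}\,\omega\leq C$. The function $\phi=\max(\abs{G}-1,0)$ is subharmonic on $\Sigma$ and vanishes outside $D$. Let $\chi\geq0$ be a fixed cut-off function supported in $B_3$ and equal to 1 on $B_2$. Then $\chi\phi$ has compact support in $\Sigma$, so
$$\int_{\Sigma'\cap B_2}\frac{i\,dG\wedge d\overline G}{4\abs{G}}\leq\int_\Sigma\chi\, i\fr\overline\fr\phi=\int_\Sigma\phi\, i\fr\overline\fr\chi\leq C\int_{\Sigma'}\abs{G}\,\omega\leq C.\qedhere$$
\end{proof}

\subsection{Proof of Theorem \ref{thm:contact}}
We first reduce to the case $\Lambda=3/2$. Let $\delta_j=\dist(X_j,Y_j)$, which is positive and tends to 0. For small $r>0$ put
$$\delta_j(r)=\dist\big(X_j\cap B(p,r),Y_j\cap B(p,r)\big)\quad\text{and}\quad\kappa(r)=\liminf_{j\to\infty}\frac{\delta_j(r)}{\delta_j}.$$
Then $1\leq\kappa(r)\leq\Lambda$, and $\kappa(r)$ increases to a limit $\kappa$ as $r$ decreases to 0. Fix $r$ such that $\kappa(r)>\frac45\kappa$. By a diagonal argument, along a subsequence there are points $x'_j\in X_j$ and $y'_j\in Y_j$, converging to $p$, with $\vert x'_j-y'_j\vert<\frac65\kappa\delta_j$. For large $j$ this is less than $\frac32\delta_j(r)$. Restricting to $B(p,r)$ and rescaling, we may thus assume that $\om=B_6$, $p=0$ and $\Lambda=3/2$.

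For large $j$, Proposition \ref{prop:curve} provides functions $G_j$ and curves $V_j$. By (iii.) the $V_j$ have locally uniformly bounded areas in $B_2\times\set{\abs{\lambda}>1}$. By (F4) a subsequence converges to a curve $V$. By (ii.) it contains a point $(0,\lambda_0)$, and it still satisfies (iii.) Since $\int_{\abs{\lambda}>1}\abs{\lambda}^{-1}dA=\infty$, the curve $V$ does not contain $\set{0}\times\set{\abs{\lambda}>1}$. Hence a branch of $V$ at $(0,\lambda_0)$ projects to a holomorphic disk through $0$ in $B_2$.

Finally, let $a\in B_2$ be a point outside $\limsup X_j$. For large $j$, a fixed ball about $a$ avoids $X_j^{\delta_j}$. By (i.), $G_j$ tends to 0 uniformly on a smaller ball, and so $V$ has no point above $a$. Thus our disk is contained in $\limsup X_j$. \hfill$\square$

\section{Sliding along a totally real surface}\label{sec:sliding}

In this section $M$ is as in Theorem \ref{thm:main}. The model to keep in mind is $M=\re^2$. Real affine maps are holomorphic and preserve $\re^2$, and yet they move any non-real point in all directions. We need a substitute for these maps when $M$ is merely smooth and has boundary.

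Recall that a smooth function on a smooth totally real submanifold $\mathcal N\subset\cc^k$ has, near any compact subset of $\mathcal N$, an {\em almost holomorphic} extension. This is a smooth extension whose $\overline\fr$ vanishes to infinite order along $\mathcal N$ (see \cite{hw, harvey-wells}).

\begin{lem}\label{lem:family}
There exist a bounded neighborhood $U$ of $M$, a smooth function $q\geq0$ on $\overline U$, a finite dimensional real Euclidean space $\mathcal A$, a number $t_1>0$, and a smooth map
$$(t,x,A)\longmapsto f_t(x,A)\in\cd,\qquad 0\leq t\leq t_1,\quad x\in\overline U,\quad A\in\mathcal A,\quad \abs{A}\leq2,$$
with the following properties.
\begin{enumerate}[(i.)]
\item The zero set of $q$ is $M$, and the Levi form of $q$ is bounded below by some $c_0>0$.
\item If $x\in M$ then $x+tf_t(x,A)\in M$.
\item If $x\notin M$, the real linear map $D_Af_t(x,A):\mathcal A\to\cd$ has a right inverse of norm at most $Cq(x)^{-1/2}$.
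\item For every $m$, those first and second derivatives of $x\mapsto f_t(x,A)$ which involve an antiholomorphic differentiation are bounded by $C_m\,q(x)^m$.
\end{enumerate}
\end{lem}

\begin{proof}
Extend $M$ across its boundary to a totally real surface $\tM$. Let $\iota:\cd\to\re^4$ be the standard real linear isometry. Let $\rho$ be a smooth real function on $\tM$ whose zero set is exactly $M$. Define
$$e=(1,\iota,i\rho):\tM\longrightarrow\cc\times\cc^4\times\cc=\cc^6,$$
and extend $e$ almost holomorphically near $M$, keeping its first component equal to 1. Put $q=\abs{\Ima e}^2$.

At points of $\tM$ the differential of $e$ is $\cc$-linear, and its four middle components are real and injective on $T\tM$. Hence their imaginary parts are injective on $iT\tM$, which is a complement of $T\tM$. So near $M$ we have
\begin{equation}\label{eq:q}
\dist(x,\tM)\leq Cq(x)^{1/2}.
\end{equation}
On $\tM$ we have $q=\rho^2$, so $q$ vanishes exactly on $M$. At a point of $M$ the Levi form of $q$ is $\xi\mapsto\frac12\abs{\fr e(\xi)}^2$, which is positive definite. This gives (i.) if $U$ is small.

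Let $\pi$ be the nearest point projection onto $\tM$. For $x\in\tM$ near $M$ and small $v\in\re^4$, put $\Gamma(x,v)=\pi(x+\iota^{-1}v)$. The manifold $\tM\times\re^4$ is totally real in $\cd\times\cc^4$, and we extend $\Gamma$ almost holomorphically near $M\times\set0$. Replacing $\Gamma(x,v)$ by $\Gamma(x,v)-\Gamma(x,0)+x$, we may assume that $\Gamma(x,0)=x$ for all $x$. For $x\in M$, the map $D_v\Gamma(x,0)$ is $\cc$-linear and its image contains $T_x\tM$, so it is onto $\cd$. Hence $D_v\Gamma$ has a uniformly bounded right inverse near $M\times\set0$.

Let $\mathcal A$ be the space of real $4\times6$ matrices, with the Hilbert--Schmidt norm. Write $M=\set{\beta\geq0}$, where $\beta$ is a smooth function on $\tM$ with $d\beta\neq0$ along $\fr M$. Let $\nu:\tM\to\re^4$ be a large positive multiple of $\iota(\nabla\beta)$, and extend it almost holomorphically. (If $\fr M=\emptyset$, take $\nu=0$.) With $v=\nu(x)+Ae(x)$, we define $f_t$ by
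$$x+tf_t(x,A)=\Gamma(x,tv),\quad\text{that is,}\quad f_t(x,A)=\int_0^1D_v\Gamma(x,stv)\,v\,ds.$$

For $x\in M$ the vector $v$ is real, so $\Gamma(x,tv)\in\tM$, and
$$\beta(\Gamma(x,tv))=\beta(x)+t\langle\iota\nabla\beta(x),v\rangle+O(t^2).$$
If the multiple defining $\nu$ is large enough, the scalar product is at least 1 near $\fr M$, for all $\abs{A}\leq2$. Thus (ii.) holds when $t_1$ is small.

We have $D_Af_t(x,A)\,\alpha=D_v\Gamma(x,tv)\,(\alpha e(x))$. So for (iii.) it is enough to solve $\alpha e(x)=\eta$, for given $\eta\in\cc^4$, by a real matrix $\alpha$ depending linearly on $\eta$, with $\abs{\alpha}\leq Cq^{-1/2}\abs{\eta}$. The matrix $\alpha_1=q^{-1}(\Ima\eta)(\Ima e)^{\mathsf T}$ has norm at most $q^{-1/2}\abs{\eta}$, and $\Ima(\alpha_1e)=\Ima\eta$. Since the first component of $e$ is 1, we can correct the real part by adding $\eta-\alpha_1e\in\re^4$ to the first column.

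Finally, \eqref{eq:q} shows that $\abs{\Ima v}\leq Cq^{1/2}$. So $x$ is within $Cq^{1/2}$ of $\tM$, and $(x,stv)$ is within $Cq^{1/2}$ of $\tM\times\re^4$. At these points $\overline\fr\nu$, $\overline\fr e$, $\overline\fr\Gamma$ and their derivatives are $O(q^m)$ for every $m$. Item (iv.) follows by the chain rule.
\end{proof}

For an integer $N$, to be fixed in a moment, and for $x\in U$ with $q(x)\leq1$, we put
\begin{align*}
R_t(x)&=\set{x+tf_t(x,A),\ \abs{A}^2\leq1+q(x)^N},\\
R^\circ_t(x)&=\set{x+tf_t(x,A),\ \abs{A}^2<1+q(x)^N}.
\end{align*}
The term $q^N$ is there to absorb the failure of $f_t$ to be holomorphic. The next proposition expresses a strict pseudoconvexity property of this family of sets.

\begin{prop}\label{prop:barrier}
There exist an integer $N$ and $q_0\in(0,1)$ with the following property. Let $0<t\leq t_1$, let $x_0\in U$ satisfy $0<q(x_0)<q_0$, and let $y_0\in R_t(x_0)$. Then there is a holomorphic map $g$, defined near $x_0$, such that $g(x_0)=y_0$ and $g(x)\in R_t^\circ(x)$ for all $x\neq x_0$ close to $x_0$.
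\end{prop}

\begin{proof}
If $y_0\in R_t^\circ(x_0)$, the constant map works, by (iii.) and the Implicit Function Theorem. Otherwise $y_0=x_0+tf_t(x_0,A_0)$, where $\abs{A_0}^2=1+q(x_0)^N$, and $A_0$ minimizes the norm in its fiber under $f_t(x_0,\cdot)$.

We write $\xi=x-x_0$, and $q$ stands for $q(x_0)$ when it has no argument. The constants $C$, $C_1$ depend only on the data of Lemma \ref{lem:family}, while $C_N$ may also depend on $N$. The symbol $o(\cdot)$ refers to $\xi\to0$, everything else being fixed.

\medskip

Let $L=D_Af_t(x_0,A_0)$. By Lagrange multipliers there is a complex linear form $\lambda$ on $\cd$ such that $\langle A_0,\alpha\rangle=\Rea\lambda(L\alpha)$ for all $\alpha\in\mathcal A$. Since $L$ is bounded and $1\leq\abs{A_0}\leq2$, item (iii.) gives
\begin{equation}\label{eq:lambda}
1/C\leq\abs{\lambda}\leq Cq^{-1/2}.
\end{equation}
We look for $g$ in the form $g(x)=x+t\gamma(\xi)$, where $\gamma$ is a holomorphic polynomial map with $\gamma(0)=f_t(x_0,A_0)$. Put $\eta=\gamma(\xi)-f_t(x,A_0)$. By (iii.) and the Implicit Function Theorem, for small $\xi$ there is $\alpha=\alpha(\xi)$ such that
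$$f_t(x,A_0+\alpha)=\gamma(\xi)\quad\text{and}\quad\abs{\alpha}\leq Cq^{-1/2}\abs{\eta}.$$
Since $f_t$ has bounded second derivatives, $\abs{L\alpha-\eta}\leq C\abs{\alpha}(\abs{\xi}+\abs{\alpha})$. Therefore, using the lower bound in \eqref{eq:lambda},
\begin{align}
\abs{A_0+\alpha}^2-\abs{A_0}^2&=2\Rea\lambda(L\alpha)+\abs{\alpha}^2\notag\\
&\leq2\Rea\lambda(\eta)+C\Big(q^{-1/2}\abs{\xi}\abs{\lambda}\abs{\eta}+q^{-1}\abs{\lambda}^2\abs{\eta}^2\Big).\label{eq:cost}
\end{align}
We have to choose $\gamma$ so that this is less than $q(x)^N-q^N$ for small $\xi\neq0$.

\medskip

Let $a=\abs{\fr q_{x_0}(\xi)}$. By Taylor's formula and (i.),
\begin{equation}\label{eq:gain}
q(x)^N-q^N\geq2\Rea\ell(\xi)+Nc_0q^{N-1}\abs{\xi}^2+N(N-1)q^{N-2}a^2+o(\abs{\xi}^2),
\end{equation}
where $\ell$ is a holomorphic polynomial of degree at most 2, without constant term, whose linear part has modulus $Nq^{N-1}a$. By (iv.),
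$$f_t(x,A_0)=\gamma_0(\xi)+\e_1(\xi)+\e_2(\xi)+o(\abs{\xi}^2),$$
where $\gamma_0$ is a holomorphic polynomial map, and $\e_k$ is homogeneous of degree $k$ in $(\xi,\overline\xi)$, with $\abs{\e_k(\xi)}\leq C_Nq^{N+1}\abs{\xi}^k$. Let $\ell'$ be the complex linear form such that $\Rea\ell'=\Rea\lambda\circ\e_1$. Let $v\in\cd$ satisfy $\lambda(v)=1$ and $\abs{v}=1/\abs{\lambda}$. We take
$$\gamma=\gamma_0+(\ell+\ell')v.$$
Then $\eta=(\ell+\ell')v-\e_1-\e_2+o(\abs{\xi}^2)$, and with the upper bound in \eqref{eq:lambda} we obtain
\begin{align*}
2\Rea\lambda(\eta)&\leq2\Rea\ell(\xi)+C_Nq^N\abs{\xi}^2+o(\abs{\xi}^2),\\
\abs{\lambda}\abs{\eta}&\leq Nq^{N-1}a+C_Nq^{N+1/2}\abs{\xi}+o(\abs{\xi}).
\end{align*}
So the right hand side of \eqref{eq:cost} is at most
$$2\Rea\ell(\xi)+C_1Nq^{N-3/2}a\abs{\xi}+C_1N^2q^{2N-3}a^2+C_Nq^N\abs{\xi}^2+o(\abs{\xi}^2).$$
Assume that $N\geq2$ and $C_1q\leq1/4$. Then
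$$C_1Nq^{N-3/2}a\abs{\xi}\leq\tfrac14N^2q^{N-2}a^2+C_1^2q^{N-1}\abs{\xi}^2\quad\text{and}\quad C_1N^2q^{2N-3}a^2\leq\tfrac14N^2q^{N-2}a^2.$$
As $N(N-1)\geq N^2/2$, comparing with \eqref{eq:gain} yields
$$\abs{A_0+\alpha}^2-1-q(x)^N\leq-\big(Nc_0-C_1^2-C_Nq\big)q^{N-1}\abs{\xi}^2+o(\abs{\xi}^2).$$
Fix $N\geq 2$ such that $Nc_0\geq C_1^2+2$, and then $q_0$ such that $C_Nq_0\leq1$ and $C_1q_0\leq1/4$. The right hand side is now negative for small $\xi\neq0$, as required.
\end{proof}

\section{Precise form of the main theorem}\label{sec:refined}

We can now prove the following stronger version of Theorem \ref{thm:main}.

\begin{thm}\label{thm:refined}
Let $M$ be as in Theorem \ref{thm:main}, and let $X$ be a bounded pseudoconcave subset of $\cd\setminus M$. Assume that some point $p\in X$ is not an interior point of the rational hull of $X\cup M$. Then there is a nonempty set $E\subset X$ such that:
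\begin{enumerate}[(i.)]
\item through every point of $E$ there passes a holomorphic disk contained in $X$;
\item the closure of $E$ in $\cd\setminus M$ is pseudoconcave. In particular $E$ accumulates on $M$.
\end{enumerate}
\end{thm}

To deduce Theorem \ref{thm:main}, take $X=\fr h(M)\setminus M$. This set is pseudoconcave by (F2). It is nonempty when $h(M)\neq M$, because $\cd\setminus M$ is connected. Since $h(M)$ is rationally convex we have $r(X\cup M)\subset h(M)$, so any point of $X$ can serve as $p$.

The assumption on $p$ cannot be removed. This is shown by taking $M$ to be the standard torus and $X=\widehat K\setminus M$, where $K\subset M$ is Alexander's example \cite{al98}.

\subsection{The first contact}
By assumption there are points $p_j\to p$ and polynomials $P_j$ which vanish at $p_j$ but have no zero on the compact set $X\cup M$. Choose $0<\e_j<\min_{X\cup M}\abs{P_j}$ and put
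$$Y_j=\set{\abs{P_j}\leq\e_j}.$$
This is a pseudoconcave subset of $\cd$, disjoint from $X\cup M$.

We keep the notation of Section \ref{sec:sliding}. Let $\chi:\cd\to[0,1]$ be a continuous function, compactly supported in $\set{x\in U,\ q(x)<q_0}\setminus\set p$, and equal to 1 on an open neighborhood $U_1$ of $M$. For $x\in X\cup M$ and $0\leq t\leq t_1$ we define
$$\mathcal C_t(x)=\set{\chi(x)f_t(x,A)+(1-\chi(x))b,\ \abs{A}^2\leq1+q(x)^N,\ b\in\cd,\ \abs{b}\leq1},$$
where $A$ plays no role if $\chi(x)=0$, and we put $S_t(x)=x+t\,\mathcal C_t(x)$. Thus $S_t(x)=R_t(x)$ on $U_1$, while $S_t(p)=\overline B(p,t)$. The sets $\mathcal C_t(x)$ are uniformly bounded, and the set of triples $(t,x,y)$ with $y\in S_t(x)$ is compact.

For large $j$ there is therefore a least time $s_j$ at which some $S_{s_j}(x)$ meets $Y_j$, and
$$0<s_j\leq\abs{p_j-p}\longrightarrow0.$$
Choose $x_j\in X\cup M$ and $y_j\in S_{s_j}(x_j)\cap Y_j$.

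\begin{lem}\label{lem:interior}
The point $x_j$ does not belong to $U_1$.
\end{lem}

\begin{proof}
If $x\in M$ then $S_t(x)\subset M$, by Lemma \ref{lem:family} (ii.) Hence $x_j\in X$.

Let $x\in X\cap U_1$ and $y\in R^\circ_{s_j}(x)$. By Lemma \ref{lem:family} (iii.) and the Implicit Function Theorem, $y$ also belongs to $R_t^\circ(x)$ for $t$ slightly less than $s_j$. So $y\notin Y_j$, by the minimality of $s_j$.

Now assume that $x_j\in U_1$, and let $g$ be the map given by Proposition \ref{prop:barrier} for $(s_j,x_j,y_j)$. By what precedes, $\abs{P_j\circ g}>\e_j$ on a punctured neighborhood of $x_j$ in $X$, whereas $\abs{P_j(g(x_j))}\leq\e_j$. Since $x_j$ is not isolated in $X$, the latter is an equality. Thus $-\log\abs{P_j\circ g}$ is pluriharmonic near $x_j$, and has a strict local maximum on $X$ at this point. This contradicts (F1).
\end{proof}

Away from $M$, the sets $Y_j$ stay at distance of order at least $s_j$ from suitable translates of $X$.

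\begin{lem}\label{lem:gap}
For every $a\in X$ there are a ball $B\Subset\cd\setminus M$ centered at $a$, a vector $v\in\cd$ and $c>0$ such that, for large $j$,
\begin{equation}\label{eq:gap}
d_{Y_j}(x+s_jv)\geq cs_j\quad\text{for all }x\in X\cap B.
\end{equation}
\end{lem}

\begin{proof}
Let $v=\chi(a)f_0(a,0)$, understood as 0 if $\chi(a)=0$. We claim that $\mathcal C_t(x)$ contains a fixed ball $B(v,c)$ when $(t,x)$ is close to $(0,a)$. If $\chi(a)<1$, take $A=0$ and let $b$ vary. If $\chi(a)=1$, take $b=0$. Then $A\mapsto\chi(x)f_t(x,A)$ is $C^1$-close to $f_0(a,\cdot)$, which is a submersion since $a\notin M$. This proves the claim.

It follows that for large $j$, for $x\in X$ close to $a$ and for $0<t<s_j$, the ball $B(x+tv,ct)$ avoids $Y_j$. Letting $t$ increase to $s_j$ gives \eqref{eq:gap}.
\end{proof}

\subsection{Conclusion}
Let $E$ be the set of points $a\in X$ for which there are, along a subsequence, points $a_j\in X$ such that
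$$a_j\to a\quad\text{and}\quad d_{Y_j}(a_j)=O(s_j).$$
We have $\abs{x_j-y_j}=O(s_j)$, and by Lemma \ref{lem:interior} the $x_j$ remain in the compact set $X\setminus U_1$. So $E$ is not empty.

Let $a\in E$, and let $B$ and $v$ be as in Lemma \ref{lem:gap}. In the ball $\frac12B$, the pseudoconcave sets $X+s_jv$ and $Y_j$ are at distance at least $cs_j$ from each other. On the other hand, the point $a_j+s_jv$ tends to $a$ and is within $O(s_j)$ of $Y_j$. By Theorem \ref{thm:contact}, $X$ contains a holomorphic disk through $a$. This proves (i.), and with it Theorem \ref{thm:main}.

\medskip

To prove (ii.), it is enough to check the criterion (F1) for $\overline E$, for polynomials, and for closed balls $\overline{B'}$ contained in a ball $B$ as in Lemma \ref{lem:gap}. If it fails, there are a polynomial $P$ and a point $a\in E\cap B'$ such that $\abs{P(a)}>1$, while $\abs{P}<1$ on $\overline E\cap\fr B'$. The functions
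$$\psi_j(x)=\log s_j-\log d_{Y_j}(x+s_jv)$$
are psh near $X\cap B$, and are at most $\log(1/c)$ on this set. Since $a\in E$, along a subsequence we have $\psi_j(a_j)\geq-C$ for some points $a_j\in X$ tending to $a$. Fix $k$ so large that $k\log\abs{P(a)}>C+\log(1/c)$.

The compact set $X\cap\fr B'\cap\set{\abs{P}\geq1}$ does not meet $E$, so $\psi_j$ tends to $-\infty$ uniformly on it. Hence for large $j$ the function $\psi_j+k\log\abs{P}$ is at most $\log(1/c)$ on $X\cap\fr B'$, and is larger than this at $a_j$. This contradicts (F1) for $X$.

Finally, by (F1) a nonempty pseudoconcave set is never compact, since the psh function $\abs{x-a}^2$ would have a strict maximum on it for a suitable $a$. So $E$ accumulates on $M$. \hfill$\square$

\begin{rmk}
The regularity of $\fr M$ was only used to get item (ii.) of Lemma \ref{lem:family}. What is needed there is a smooth field of directions pointing into $M$ along with a uniform cone around them. So the proof also applies to surfaces with corners.
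\end{rmk}

\section{Miscellaneous applications and remarks}\label{sec:misc}

\subsection{Hulls of neighborhoods}
We prove Theorem \ref{thm:sard}. Since $h(K_s)=\bigcap_{s'>s}h(K_{s'})$, we can define
$$u(x)=\min\set{s\geq0,\ x\in h(K_s)},$$
and then $\set{u\leq s}=h(K_s)$. Hulls commute with translations, so $h(K_s)+\tau\subset h(K_{s+\abs{\tau}})$. Hence $u$ is 1-Lipschitz. The set $\set{u<s'}$ is the increasing union of the interiors of the $h(K_s)$ for $s<s'$. It is therefore pseudoconvex, and $\set{u\geq s'}$ is pseudoconcave in $\cd$.

Fix $s>0$ and let $X=\fr h(K_s)\setminus K_s$. This set is pseudoconcave in $\cd\setminus K_s$, and $u=s$ on it. Let $p\in X$ be a point where $u$ is differentiable, with $\nabla u(p)\neq0$. Put $y_j=p+\nabla u(p)/j$ and $Y_j=\set{u\geq u(y_j)}$. For large $j$,
$$\dist(X,Y_j)\geq u(y_j)-s\geq\tfrac12\abs{\nabla u(p)}\abs{y_j-p}.$$
By Theorem \ref{thm:contact}, $X$ contains a disk through $p$. By Rademacher's theorem and the coarea formula, for almost every $s$, the set of points of $\set{u=s}$ where $\nabla u$ is zero or undefined has zero 3-dimensional Hausdorff measure. This gives the first assertion.

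For the density, discard the countably many values which $u$ takes at its local minima. Then any small ball $B$ centered on $X$ meets both of the open sets $\set{u<s}$ and $\set{u>s}$. The set $X$ separates them in $B$, so $X\cap B$ has positive 3-dimensional measure. \hfill$\square$

\subsection{The Levi problem}
We prove Theorem \ref{thm:levi}. On a Stein surface continuous psh functions separate points, which gives one implication. Conversely, assume that $S$ has a continuous psh exhaustion $u$ and is not Stein. Pseudoconcavity being local, it makes sense in $S$.

We first recall why $S$ contains a nonempty compact pseudoconcave set. By the Hahn--Banach theorem, a compact subset of $S$ either has a neighborhood carrying a smooth strictly psh function, or supports a nonzero positive $dd^c$-closed current of bidimension $(1,1)$. The support of such a current satisfies the local maximum principle (see \cite{sibony} for both facts). Suppose that every set $\set{u\leq c}$ had a strictly psh function $\psi$ in its neighborhood. Then $\psi-\log(c-u)$ would be a continuous strictly psh exhaustion of $\set{u<c}$. By Narasimhan's theorem \cite{narasimhan} these open sets would be Stein and Runge in one another, and $S$ would be Stein.

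By (F1), a decreasing intersection of compact pseudoconcave sets is pseudoconcave. So there is a minimal nonempty compact pseudoconcave set $X$. Every continuous psh function $v$ on $S$ is constant on $X$. Indeed, the set where $v\vert_X$ attains its maximum is pseudoconcave, as one sees by applying (F1) on $X$ to $\log\abs{P}+kv$ with $k$ large.

Fix $p\in X$. If all continuous psh functions are constant on some neighborhood of $p$, we are done. Otherwise there are points $p_n\to p$ and continuous psh functions $v_n$ with $v_n(p_n)\neq v_n(p)$. Choosing small numbers $\e_n>0$ inductively, we get a continuous psh function $v=\sum\e_ne^{v_n}$ such that $v(p_n)\neq v(p)$ for all $n$. By the maximum principle, $v$ takes values larger than $v(p)$ arbitrarily close to $p$.

Let $Y_j=\set{v\geq v(p)+1/j}$. These sets are pseudoconcave and disjoint from $X$, and their distance to $X$, for a Riemannian metric on $S$, tends to 0. Since $X$ is compact, for large $j$ this distance is attained by a pair $(x_j,y_j)$, and along a subsequence both points converge to a point of $X$. In a chart at this point Theorem \ref{thm:contact} applies, and it provides a holomorphic disk in $X$. All continuous psh functions are constant on this disk. \hfill$\square$

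\subsection{Hopf's lemma and Sibony's example}
Theorem \ref{thm:contact} also shows that the Hopf lemma fails at every point of a Wermer example.

\begin{prop}
Let $X$ be pseudoconcave in $\om$, and let $p\in X$ be a point lying on no holomorphic disk contained in $X$. Let $u\geq0$ be a psh function on $\om$ such that $u\leq d_X^\alpha$ for some $\alpha>0$. Then $u(y)=o(d_X(y)^\alpha)$ as $y\to p$.
\end{prop}

\begin{proof}
Otherwise there are points $y_j\to p$ with $u(y_j)\geq c\,d_X(y_j)^\alpha>0$. The set $Y_j=\set{u\geq u(y_j)}$ is pseudoconcave, and $\dist(X,Y_j)\geq u(y_j)^{1/\alpha}\geq c^{1/\alpha}d_X(y_j)$. Theorem \ref{thm:contact} then gives a disk through $p$ in $X$.
\end{proof}

In Sibony's example, described in \cite{du}, a nonnegative $C^{1,1}$ solution $u$ of $(dd^cu)^2=0$ in the unit ball vanishes exactly on a Wermer example $X$. It is shown in \cite[\S 4.1]{du} that $\Delta u=0$ almost everywhere on $X$. The proposition gives more: $u=o(d_X^2)$ at every point of $X$ inside the ball.

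\subsection{Some open questions}
The following problems are not settled by our method.
\begin{itemize}
\item[-] Does Theorem \ref{thm:main} hold for surfaces with complex tangencies? The first case to consider is that of finitely many hyperbolic points. Lemma \ref{lem:family} has no obvious analogue near such a point.
\item[-] In Theorem \ref{thm:main}, is the union of the disks dense in $\fr h(M)\setminus M$?
\item[-] In Theorem \ref{thm:sard}, can one take every $s>0$?
\end{itemize}

\end{document}
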